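\documentclass[a4paper,oneside,reqno,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage[a4paper,hmargin=2.2cm,vmargin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\title{A sharp plank theorem for spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite family of planks covering the unit sphere
in $\R^d$, $d\ge3$, has total width at least~$2$, with equality only
for parallel planks. Thus the boundary of a ball is as expensive to
cover as the ball itself. For $d=3$ this is a classical consequence of
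Archimedes' formula for the area of a spherical zone. For $d\ge4$ it
settles a conjecture recorded by Glazyrin, Karasev, and Polyanskii.
More generally, if finitely many closed convex sets cover the sphere,
then the inradii of their intersections with the unit ball add up to at
least one, which strengthens a theorem of Kadets. The same method
extends Ball's complex plank theorem to arbitrary orthogonal projections
and arbitrary intervals. All these bounds are best possible.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{plank} of width $w>0$ in $\R^d$ is the set of points at distance
at most $w/2$ from a hyperplane. The \emph{width} $w(K)$ of a convex body
$K$ is the least width of a single plank containing it. We write $B$ for
the closed unit ball in $\R^d$ and $S^{d-1}$ for its boundary.

Answering a question that goes back to Tarski~\cite{tarski},
Bang~\cite{bang} showed that planks covering $K$ have total width at
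least $w(K)$. The annulus problem of Andr\'as Bezdek~\cite{bezdek} asks
how much of the interior of $K$ may stay uncovered before this bound
fails. Bakaev and Yehudayoff~\cite{BY} proved that it survives the
removal of a sufficiently small concentric disk from a disk. For the
unit cube in $\R^d$, Bakaev and Polyanskii~\cite{BP} found the exact
answer: a homothetic hole may have side length up to $1-1/d$.

For the ball, the strongest conceivable answer is that the entire
interior may be removed. This is false in the plane, where $m$ planks of
width $1-\cos(\pi/m)$ cover the unit circle. It is true in $\R^3$: by
Archimedes' theorem, a plank of width $w$ covers at most the fraction
$w/2$ of the area of $S^2$. This is the argument by which
Moese~\cite{moese} obtained the first plank theorem in 1932, and
W.~Kuperberg pointed out its relevance to annuli; see~\cite{bezdek}.

Glazyrin, Karasev, and Polyanskii~\cite[Conjecture~1.17]{GKP} record the
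conjecture that the same is true for every $d\ge4$, and note that the
case of at most three planks reduces to Moese's result. The standard
tools do not reach it. Bang's lemma gives a point of the ball, but not a
point of the sphere. No probability measure can replace area: after
averaging over rotations it would be uniform, and for $d\ge4$ the uniform
measure of a thin central plank exceeds half of its width. Finally, the
sharp theorems on spherical zones and segments~\cite{JP,GKP} concern
angular widths, which can be much larger than Euclidean widths.
We prove the conjecture and determine the case of equality.

\begin{theorem}\label{thm:planks}
Let $d\ge3$. If finitely many planks cover $S^{d-1}$, then their total
width is at least~$2$. Equality holds only if the planks are parallel
and tile a plank circumscribed about $B$.
\end{theorem}

This solves the annulus problem for balls in every dimension $d\ge3$,
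for holes of any size, shape, and position. It also provides a large hole
in every centrally symmetric convex body $K\subset\R^d$, $d\ge3$. Indeed,
the largest ball $H\subset K$ concentric with $K$ has diameter $w(K)$, so
planks covering $K\setminus\inter H$ have total width at least $w(K)$.
We do not determine the largest admissible hole in the planar disk.

Our second result replaces planks by arbitrary convex sets. Let
$\rho(D)$ denote the inradius of a compact convex set $D$, with
$\rho(D)=0$ if $\inter D=\varnothing$. Kadets~\cite{kadets} proved that
the inradii of convex bodies covering $B$ add up to at least one. We show
that it is enough to cover the boundary.

\begin{theorem}\label{thm:convex}
Let $d\ge3$. If closed convex sets $C_1,\ldots,C_m\subset\R^d$ cover
$S^{d-1}$, then
\[
 \sum_{i=1}^m\rho(C_i\cap B)\ge1.
\]
\end{theorem}

For example, if $B$ is cut into finitely many convex bodies, then the
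pieces meeting $S^{d-1}$ already satisfy Kadets's inequality, and all the
inner pieces may be ignored. Parallel planks again give equality.

The third result is a complex counterpart of Theorem~\ref{thm:planks}.

\begin{theorem}\label{thm:complex}
Let $\Pi_1,\ldots,\Pi_m$ be orthogonal projections onto nonzero proper
complex subspaces of $\CC^d$, and let $I_1,\ldots,I_m\subset[0,1]$ be
closed intervals of total length less than one. Then there is a unit
vector $z\in\CC^d$ such that $\|\Pi_iz\|^2\notin I_i$ for all $i$.
\end{theorem}

The constant is optimal, as equal projections show. For projections of
rank one and intervals with left endpoint $0$, Theorem~\ref{thm:complex}
becomes Ball's complex plank theorem~\cite{ball}.

The proofs rest on a local version of the area argument. To each plank we
attach a \emph{potential}, a function of the coordinate across the plank.
On $S^2$, its Laplacian would be roughly the indicator function of the
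plank minus half of the width. We maximize the sum of the potentials over
$S^{d-1}$. If the maximum point lies in a plank, we pass to a great
two-dimensional sphere through this point and the unit normal of that
plank, and we compute the Laplacian there. The other planks may become
much wider in this section, so counting areas gives nothing. The main
point is that the lower bound for the Laplacians of their potentials does
not get worse.

Finding an uncovered point by maximizing one global function is Bang's
idea~\cite{bang}. Examining a maximum on a low-dimensional section comes
from the polynomial method of Ortega-Moreno~\cite{OM1,OM2} and
Zhao~\cite{zhao}, developed further in~\cite{GKP}. In those works the
function is the modulus of a polynomial, or a product of powers of such
moduli, and the section is a great circle or a complex projective line.
In the proof of Theorem~\ref{thm:convex}, we follow Kadets~\cite{kadets}
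in replacing a convex set by the half-spaces that touch its inscribed
ball.

\section{Potentials and the maximum principle}\label{sec:potentials}

A \emph{density} is a real polynomial $\mu$ that is nonnegative on
$[-1,1]$. Its \emph{mass} is the number
\[
 r=\frac12\int_{-1}^1\mu(s)\,ds.
\]
We use densities as smooth majorants of step functions:
\begin{equation}\label{eq:majorant}
\parbox{0.82\textwidth}{if $g\ge0$ is a step function on $[-1,1]$ and
$\int_{-1}^1g<2r$, then there is a density $\mu$ of mass $r$ with
$\mu\ge g$ on $[-1,1]$.}
\end{equation}
To see this, choose a continuous majorant of $g$ whose integral is still
less than $2r$, approximate it uniformly from above by a polynomial, and
add a nonnegative constant to adjust the mass.

A \emph{potential} of a density $\mu$ of mass $r$ is a polynomial $\psi$
satisfying
\begin{equation}\label{eq:potential}
 (1-t^2)\,\psi'(t)=\int_{-1}^t\bigl(\mu(s)-r\bigr)\,ds.
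\end{equation}
The right-hand side is a polynomial vanishing at $t=\pm1$. Hence a
potential exists, and it is unique up to an additive constant.

We compose potentials with affine functions on the two-dimensional
sphere. A function
\[
 \ell(y)=c+\langle a,y\rangle,\qquad y\in S^2,
\]
where $c\in\R$ and $a\in\R^3$, is \emph{admissible} if its values lie in
$[-1,1]$, that is, if $|c|+\|a\|\le1$. Its \emph{defect} is
\[
 \delta(\ell):=\frac{(1-|c|)^2-\|a\|^2}{4}\in\Bigl[0,\frac14\Bigr].
\]
We call $\ell$ \emph{full} if $c=0$ and $\|a\|=1$. In this case
$\delta(\ell)=0$.

Let $\Delta$ be the Laplace--Beltrami operator on $S^2$. If $\ell$ is
full, then \eqref{eq:potential} says that
$\Delta(\psi\circ\ell)=\mu\circ\ell-r$. Integrating this identity over
$S^2$ recovers Archimedes' theorem. The next lemma uses it at a single
point instead, and only one of the affine functions has to be full.

\begin{lemma}\label{lem:maximum}
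For $1\le i\le m$, let $\mu_i$ be a density of mass $r_i$ with potential
$\psi_i$, and let $\ell_i$ be an admissible function on $S^2$. Suppose
that $\sum_i\psi_i\circ\ell_i$ attains its maximum at $y\in S^2$ and that
$\ell_k$ is full. Then
\[
 \mu_k(\ell_k(y))\le\sum_{i=1}^m\bigl(1-\delta(\ell_i)\bigr)r_i
 \le\sum_{i=1}^mr_i.
\]
\end{lemma}

\begin{proof}
The Laplacian of a smooth function is nonpositive at a maximum point.
By Lemma~\ref{lem:laplacian}, which is proved in
Section~\ref{sec:estimate},
\[
 0\ge\sum_{i=1}^m\Delta(\psi_i\circ\ell_i)(y)
 \ge\mu_k(\ell_k(y))-r_k-\sum_{i\ne k}\bigl(1-\delta(\ell_i)\bigr)r_i.
\]
Since $\delta(\ell_k)=0$, this is the required inequality.
\end{proof}

\section{The case of planks}\label{sec:planks}

\begin{proof}[Proof of Theorem~\ref{thm:planks}]
Let the planks be
\[
 P_i=\{x\in\R^d:\langle n_i,x\rangle\in J_i\},\qquad 1\le i\le m,
\]
where $n_i$ is a unit vector and $J_i$ is a closed interval of length
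$w_i$. We prove the stronger inequality
\begin{equation}\label{eq:stability}
 \sum_{i=1}^mw_i\ge2+\frac{\kappa}{4},
 \qquad\text{where}\quad
 \kappa:=\min_{\dim E=3}\ \sum_{i=1}^mw_i\dist(n_i,E)^2.
\end{equation}
Here $E$ ranges over the three-dimensional linear subspaces of $\R^d$,
and the minimum is attained by compactness.

Fix $\eta>0$. By~\eqref{eq:majorant}, there are densities $\mu_i$ of mass
$r_i=(1+\eta)w_i/2$ such that $\mu_i\ge1$ on $J_i\cap[-1,1]$. Let
$\psi_i$ be their potentials, and let $x_0$ be a maximum point of
\[
 x\longmapsto\sum_{i=1}^m\psi_i(\langle n_i,x\rangle)
\]
on $S^{d-1}$. This point belongs to some plank $P_k$, so
$\mu_k(\langle n_k,x_0\rangle)\ge1$.

As $d\ge3$, there is a three-dimensional subspace $E$ containing $x_0$
and $n_k$. Identify $E\cap S^{d-1}$ with $S^2$. On this sphere,
$\langle n_i,y\rangle$ equals $\ell_i(y):=\langle a_i,y\rangle$, where
$a_i$ is the orthogonal projection of $n_i$ onto $E$. Thus every $\ell_i$
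is admissible, $\ell_k$ is full, and
\[
 \delta(\ell_i)=\frac{1-\|a_i\|^2}{4}=\frac{\dist(n_i,E)^2}{4}.
\]
Lemma~\ref{lem:maximum}, applied at $y=x_0$, gives
\[
 1\le\frac{1+\eta}{2}\sum_{i=1}^mw_i
 \Bigl(1-\frac{\dist(n_i,E)^2}{4}\Bigr)
 \le\frac{1+\eta}{2}\Bigl(\sum_{i=1}^mw_i-\frac{\kappa}{4}\Bigr).
\]
Letting $\eta\to0$, we obtain~\eqref{eq:stability}.

Now suppose that $\sum_iw_i=2$. Then $\kappa=0$, so all the normals lie
in one three-dimensional subspace $E$. The zones
$Z_i=P_i\cap E\cap S^{d-1}$ cover a sphere of area $4\pi$, and the area
of $Z_i$ is $2\pi$ times the length of $J_i\cap[-1,1]$. It follows that
$J_i\subset[-1,1]$ for all $i$ and that any two zones intersect in a set
of area zero.

Choose $n_i=n_1$ for the planks parallel to $P_1$, and let $T$ be the
union of their intervals $J_i$. Assume that $T\ne[-1,1]$. Since $T$ is a
finite union of closed intervals of positive length, it has a boundary
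point $t_0\in(-1,1)$. Consider the circle
\[
 \Gamma=\{y\in E\cap S^{d-1}:\langle n_1,y\rangle=t_0\}.
\]
Each point of $\Gamma$ is a limit of points of the sphere that lie in no
plank parallel to $P_1$. Hence $\Gamma$ is covered by the remaining
planks. Their boundary hyperplanes meet $\Gamma$ in finitely many points,
so some point of $\Gamma$ is interior to a plank $P_j$ that is not
parallel to $P_1$. Then $Z_j$ overlaps, in positive area, the zone of a
plank that is parallel to $P_1$ and contains $\Gamma$. This contradiction
shows that $T=[-1,1]$. The planks parallel to $P_1$ therefore use up the
total width $2$. So there are no other planks, and the intervals $J_i$
tile $[-1,1]$.
\end{proof}

\section{An estimate on the two-dimensional sphere}\label{sec:estimate}

\begin{lemma}\label{lem:laplacian}
Let $\mu$ be a density of mass $r$ with potential $\psi$, and let $\ell$
be an admissible function on $S^2$. Then
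\[
 \Delta(\psi\circ\ell)\ge-\bigl(1-\delta(\ell)\bigr)r.
\]
If $\ell$ is full, then $\Delta(\psi\circ\ell)=\mu\circ\ell-r$.
\end{lemma}

\begin{proof}
Write $\ell(y)=c+\langle a,y\rangle$. If $a=0$, then the left-hand side
vanishes and there is nothing to prove. Otherwise $|\ell|<1$ outside a
set of at most two points. As $\psi\circ\ell$ is smooth, it suffices to
consider the points where $|\ell|<1$.

For $|t|<1$, put
\[
 p(t):=\frac12\int_{-1}^t\mu(s)\,ds
 \quad\text{and}\quad
 q(t):=\frac12\int_t^1\mu(s)\,ds.
\]
Then $p,q\ge0$ and $p+q=r$. The right-hand side of~\eqref{eq:potential}
is $2p-r(1+t)=p(1-t)-q(1+t)$. Using $p'=-q'=\mu/2$, we get
\begin{equation}\label{eq:derivatives}
 \psi'=\frac{p}{1+t}-\frac{q}{1-t}
 \quad\text{and}\quad
 \psi''=\frac{\mu}{1-t^2}-\frac{p}{(1+t)^2}-\frac{q}{(1-t)^2}.
\end{equation}

Linear functions on $S^2$ are eigenfunctions of $\Delta$ with eigenvalue
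$-2$, and the spherical gradient of $\ell$ is the tangential component of
$a$. Therefore
\[
 \Delta\ell=-2(\ell-c)
 \quad\text{and}\quad
 \|\nabla\ell\|^2=\|a\|^2-(\ell-c)^2.
\]
Completing the square gives, for either choice of sign,
\begin{equation}\label{eq:logarithm}
 \pm\frac{\Delta\ell}{1\pm\ell}-\frac{\|\nabla\ell\|^2}{(1\pm\ell)^2}
 =\frac{(\ell-c)^2\mp2(\ell-c)(1\pm\ell)-\|a\|^2}{(1\pm\ell)^2}
 =\frac{(1\pm c)^2-\|a\|^2}{(1\pm\ell)^2}-1.
\end{equation}
Substituting \eqref{eq:derivatives} and \eqref{eq:logarithm} into the
chain rule
$\Delta(\psi\circ\ell)=\psi''(\ell)\|\nabla\ell\|^2+\psi'(\ell)\Delta\ell$,
we obtain
\begin{equation}\label{eq:identity}
 \Delta(\psi\circ\ell)+r
 =\mu(\ell)\,\frac{\|\nabla\ell\|^2}{1-\ell^2}
 +p(\ell)\,\frac{(1+c)^2-\|a\|^2}{(1+\ell)^2}
 +q(\ell)\,\frac{(1-c)^2-\|a\|^2}{(1-\ell)^2}.
\end{equation}
The first term on the right is nonnegative. In the other two fractions,
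the numerators are at least $4\delta(\ell)\ge0$ and the denominators are
at most $4$. Hence the right-hand side is at least
$(p(\ell)+q(\ell))\delta(\ell)=r\delta(\ell)$, which proves the
inequality. If $\ell$ is full, then these two numerators vanish and
$\|\nabla\ell\|^2=1-\ell^2$, so the right-hand side
of~\eqref{eq:identity} equals $\mu(\ell)$.
\end{proof}

\section{Coverings by arbitrary convex sets}\label{sec:convex}

A convex set need not lie in a plank whose width is twice its inradius,
so one potential is not enough. We attach to such a set the maximum of
several potentials in different directions. Each of them has mass only
slightly larger than the inradius, and only one of them is used at the
maximum point.

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
We may assume that every set $D_i=C_i\cap B$ is nonempty. Suppose that
$\sum_i\rho(D_i)<1$, and choose numbers $r_i>\rho(D_i)$ with
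$\sum_ir_i<1$. Lemma~\ref{lem:convex} below, applied to $D_i$ and $r_i$,
provides finitely many unit vectors $u_{ij}$ and densities $\mu_{ij}$ of
mass $r_i$ with potentials $\psi_{ij}$. Let $x_0$ be a maximum point of
the continuous function
\[
 \Phi(x):=\sum_{i=1}^m\max_j\psi_{ij}(\langle u_{ij},x\rangle)
\]
on $S^{d-1}$, and choose $k$ with $x_0\in D_k$.

For each $i$, select an index $j$ at which the $i$th maximum is attained
for $x=x_0$, and denote the corresponding vector, density, and potential
by $u_i$, $\mu_i$, and $\psi_i$. By Lemma~\ref{lem:convex}, we can make
the selection for $i=k$ so that $\mu_k(\langle u_k,x_0\rangle)\ge1$. The
function $\sum_i\psi_i(\langle u_i,x\rangle)$ is at most $\Phi(x)$ and
agrees with it at $x_0$. Hence it also attains its maximum on $S^{d-1}$
at $x_0$.

Restrict this function to the unit sphere of a three-dimensional subspace
containing $x_0$ and $u_k$. There all the functions
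$\langle u_i,\cdot\rangle$ are admissible and the $k$th one is full.
Lemma~\ref{lem:maximum} yields the contradiction
\[
 1\le\mu_k(\langle u_k,x_0\rangle)\le\sum_{i=1}^mr_i<1.
 \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:convex}
Let $D\subset B$ be a nonempty compact convex set, and let $\rho(D)<r<1$.
Then there are finitely many unit vectors $u_j$ and densities $\mu_j$ of
mass $r$ with potentials $\psi_j$ such that the following holds. For
every $x\in D$, the maximum
\[
 \max_j\psi_j(\langle u_j,x\rangle)
\]
is attained at some index $j$ with $\mu_j(\langle u_j,x\rangle)\ge1$.
\end{lemma}

\begin{proof}
Put $\rho=\rho(D)$ and choose a point $o$ with $o+\rho B\subset D$. There
are finitely many unit vectors $u_j$ and numbers $\lambda_j>0$ such that
\begin{equation}\label{eq:contact}
 \sum\nolimits_j\lambda_ju_j=0
 \quad\text{and}\quad
 \langle u_j,x-o\rangle\le\rho\quad\text{for all $x\in D$ and all $j$}.
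\end{equation}
Indeed, if $\rho=0$, take the two unit normals of a hyperplane containing
$D$. If $\rho>0$, consider the unit vectors $u$ with
$o+\rho u\in\partial D$. Each of them is an outer normal of $D$ at
$o+\rho u$. Their convex hull contains the origin, since otherwise the
ball $o+\rho B$ could be moved into $\inter D$ and enlarged.

As $o+\rho B\subset B$, the point $z=o/(1-\rho)$ belongs to $B$. Set
\[
 s_j:=\langle u_j,z\rangle
 \quad\text{and}\quad
 c_j:=\langle u_j,o\rangle+\rho=s_j+\rho(1-s_j),
\]
so that $-1\le s_j\le c_j\le1$. Let $A$ be the set of indices with
$s_j<1$. It is nonempty because $\sum_j\lambda_js_j=0$. For every
$x\in B$, we have
\[
 \sum\nolimits_j\lambda_j\bigl(\langle u_j,x\rangle-s_j\bigr)=0,
\]
and the terms with $j\notin A$ are nonpositive. Consequently,
\begin{equation}\label{eq:some-index}
 \text{for every $x\in B$ there is $j\in A$ with }
 \langle u_j,x\rangle\ge s_j.
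\end{equation}
From now on we keep only the indices in $A$.

For $j\in A$, let $g_j$ be the step function equal to $r$ on $[-1,s_j)$,
to $1$ on $[s_j,c_j]$, and to $0$ on $(c_j,1]$. Since $s_j<1$ and
$\rho<r$,
\[
 \int_{-1}^1g_j=r(1+s_j)+\rho(1-s_j)<2r.
\]
By~\eqref{eq:majorant}, there is a density $\mu_j\ge g_j$ of mass $r$.
Let $\psi_j$ be its potential normalized by $\psi_j(s_j)=0$. We have
$\mu_j\ge r$ on $[-1,c_j]$, so \eqref{eq:potential} shows that $\psi_j$
is nondecreasing on this interval.

Let $x\in D$ and put $t_j=\langle u_j,x\rangle$. By~\eqref{eq:contact},
$t_j\in[-1,c_j]$ for every $j\in A$. Thus $\psi_j(t_j)\ge0$ if
$t_j\ge s_j$, and $\psi_j(t_j)\le0$ if $t_j<s_j$.
By~\eqref{eq:some-index}, indices of the first kind exist, so the maximum
over $A$ is attained at one of them. For this index, $t_j\in[s_j,c_j]$,
and hence $\mu_j(t_j)\ge g_j(t_j)=1$.
\end{proof}

\section{The complex case}\label{sec:complex}

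Here complex projective lines play the role of the two-dimensional
spheres.

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
For a unit vector $z\in\CC^d$, put $f_i(z):=2\|\Pi_iz\|^2-1\in[-1,1]$.
Choose numbers $r_i$ greater than the lengths of the intervals $I_i$ with
$\sum_ir_i<1$. By~\eqref{eq:majorant}, there are densities $\mu_i$ of
mass $r_i$ such that $\mu_i(2s-1)\ge1$ for all $s\in I_i$. Let $\psi_i$
be their potentials, and let $z_0$ maximize $\sum_i\psi_i(f_i(z))$ over
all unit vectors. We claim that $\|\Pi_kz_0\|^2\notin I_k$ for every $k$.

Fix $k$. The range and the kernel of $\Pi_k$ are both nonzero, so we can
choose unit vectors $e_1$ in the range and $e_2$ in the kernel whose
complex span contains $z_0$. The Hopf map
\[
 \alpha e_1+\beta e_2\longmapsto
 y=\bigl(2\operatorname{Re}\alpha\bar\beta,\
         2\operatorname{Im}\alpha\bar\beta,\
         |\alpha|^2-|\beta|^2\bigr)
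\]
sends the unit vectors of this span onto $S^2$. On these vectors,
\[
 |\alpha|^2=\frac{1+y_3}{2},\qquad
 |\beta|^2=\frac{1-y_3}{2},\qquad
 \alpha\bar\beta=\frac{y_1+\mathrm{i}y_2}{2},
\]
so every Hermitian form in $(\alpha,\beta)$ is an affine function of $y$.
Hence $f_i(\alpha e_1+\beta e_2)=\ell_i(y)$ for some admissible functions
$\ell_i$, and $\ell_k(y)=y_3$ is full. The sum $\sum_i\psi_i\circ\ell_i$
attains its maximum at the image of $z_0$. By Lemma~\ref{lem:maximum},
\[
 \mu_k\bigl(2\|\Pi_kz_0\|^2-1\bigr)\le\sum_{i=1}^mr_i<1,
\]
and therefore $\|\Pi_kz_0\|^2\notin I_k$.
\end{proof}

\subsection*{Declaration on the Use of AI}
The proofs and the text of this paper were produced by the AI model
Claude.

\end{document}
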